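\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\mathrm{val}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{What Does It Cost to Choose Data in Advance?\\ Sharp Bounds for Near-Optimal Decisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many observations of an unknown objective are needed for a near-optimal decision when all of them must be chosen before any is seen. We consider $0/1$ packing programs in which each variable appears in at most two constraints. These include assignment, matching, and hiring under quotas. Our main result holds for arbitrary independent priors: if an adaptive procedure makes $B\ge1$ queries on average, then a fixed dataset of $O(B/\eps^3)$ queries earns a $1-\eps$ fraction of its value. We prove that the exponent $3$ is optimal. We also determine, up to a factor $\eps^{-o(1)}$, how much fixed data is needed to compete with full information in the stochastic matching problem. If edges exist with probability at least $p$, the answer is $1/(\eps p)+1/\eps^2$ queries per matched pair. The best earlier lower bound we know of is $\log(1/\eps)/p$.
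\end{abstract}

\section{Introduction}

A decision-maker who cannot observe every parameter of an optimization problem has to choose which ones to measure. Bennouna, Bennouna, Amin and Ozdaglar \cite{BBAO25} made this choice precise for linear programs whose objective vector lies in a known open convex set. A dataset is a list of linear measurements of that vector, fixed before any outcome is known. They proved that it determines the optimal decision exactly when it spans the differences between the optimal solutions that the uncertainty set can produce.

This criterion can ask for a great deal. If each variable may turn out profitable or unprofitable regardless of the others, then every coordinate must be measured, even when a decision uses only a few. To save data we have to accept a small loss, and approximate optimality is one of the directions left open in \cite{BBAO25}. We place a prior on the objective, allow the loss of an $\eps$ fraction of the expected value, and ask two questions.
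\begin{enumerate}
\item How much more data does a fixed dataset need than a procedure that reacts to each observation?
\item How large must a fixed dataset be to do almost as well as full information?
\end{enumerate}

Hiring, the running example of \cite{BBAO25}, shows what is at stake. An organization hires under quotas, and an interview reveals the value of one candidate. A committee that works sequentially can direct its later interviews to the places that are still unfilled. A committee that must announce its interview list on the first day has to prepare for every pattern of vacancies. There are exponentially many such patterns, so one might expect its overhead to grow with the size of the problem. We show that the overhead depends only on $\eps$, and we find the exponent.

These questions meet three lines of research.

\paragraph{Sufficient Datasets.}
The characterization in \cite{BBAO25} was extended to broader uncertainty and query sets in \cite{BBAO26}. Ye, Amin and Ozdaglar \cite{YAO26} proved that finding a smallest sufficient dataset is NP-hard, and gave a sequential procedure for individual objective vectors. These works require exact optimality. We bound the size of approximately sufficient datasets independently of the number of variables.

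\paragraph{Stochastic Probing.}
The adaptivity gap compares the values of adaptive and non-adaptive policies under the same budget. It is constant for several classes of objectives \cite{GNS17,BSZ19} and unbounded for general packing constraints \cite{RS26}. We instead require nearly the same value and compare the budgets.

\paragraph{Stochastic Matching.}
The closest work concerns the second question, for matchings in a graph whose edges exist independently with probability at least $p$. Blum et al.\ \cite{Blum} introduced the problem. The first $(1-\eps)$-approximations with a bounded number of queries per vertex appear in \cite{BDH20,BD20}. For unit weights, that number was reduced to $\mathrm{poly}(1/p)$ for fixed $\eps$ in \cite{ABGR25}, and to $\mathrm{poly}(1/(\eps p))$ by Behnezhad \cite{B26}. A recent preprint \cite{Settle26} obtains the optimal dependence $O_\eps(1/p)$ for weighted graphs. To our knowledge the dependence on $\eps$ has remained undetermined. The lower bound recorded in \cite{Settle26} is the bound $\Omega(\log(1/\eps)/p)$ of \cite{AKL16}.

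We use several ideas from this literature. Sampling variables according to a benchmark's marginals, and treating frequent and rare variables separately, appear in \cite{BFHR19,DKP23}. The importance of making the matched status of different vertices nearly independent was identified in \cite{BDH20}, and \cite{ABGR25} derived such independence from bounds on influence. Ruzsa--Szemer\'edi graphs were recognized as a barrier for the problem in \cite{AKL16}. Prices that enforce constraints in expectation are a standard tool in mechanism design \cite{Alaei}.

\paragraph{Contributions.}
We treat $0/1$ packing programs with at most two constraints per variable.
\begin{itemize}
\item \textbf{The Cost of Non-Adaptivity.} For every independent prior and every adaptive policy, querying each variable $12/\eps^3$ times as often as the policy does recovers a $1-\eps$ fraction of its value (Theorem~\ref{thm:main}). The factor does not depend on the program or on any parameter of the prior. No fixed dataset can improve the exponent $3$ in general (Theorem~\ref{thm:adlower}).
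\item \textbf{The Size of Approximately Sufficient Datasets.} In weighted stochastic matching on general graphs, $O(\log(1/\eps)/(\eps p)+1/\eps^2)$ queries per matched pair suffice. For unit weights the same bound holds for the maximum number of queries at a vertex (Theorem~\ref{thm:upper}). Both terms are necessary up to a factor $\eps^{-o(1)}$, already for bipartite graphs with unit weights (Theorem~\ref{thm:lower}).
\item \textbf{A Link to Exact Sufficiency.} The near-minimal dataset is obtained by charging a price for each constraint and taking the exactly sufficient dataset of the priced task (Remark~\ref{rem:exact}).
\end{itemize}

\section{Problem Formulation}

Let $A\in\{0,1\}^{U\times E}$ have at most two ones in each column, and let $b\in\mathbb Z^U$ be positive. The task is
\[
\max_{x\in\cX}c^\top x,\qquad \cX=\mathrm{conv}\{x\in\{0,1\}^E: Ax\le b\}.
\]
When $A$ is totally unimodular, $\cX$ is simply $\{x\in[0,1]^E:Ax\le b\}$. After adding redundant rows $x_e\le1$, we may assume that each column has exactly two ones. We view constraints as the vertices, and variables as the edges, of a loopless multigraph. The extreme points of $\cX$ are the sets $M\subset E$ with $\deg_u(M)\le b_u$ for all $u$, which we call \emph{feasible}. For $s\in\R^E$ we write $s(M)=\sum_{e\in M}s_e$.

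The values $c_e$ are independent and integrable, with known laws and means $\mu_e$. They may be negative. A query reveals one $c_e$. Throughout, $0<\eps\le1/2$.

\begin{definition}[$\eps$-Sufficient Dataset]
For a dataset $\cD\subset E$, let $c^\cD_e=c_e$ if $e\in\cD$ and $c^\cD_e=\mu_e$ otherwise. Set
\[
\val(\cD)=\E\max_{x\in\cX}(c^\cD)^\top x,\qquad \opt=\val(E).
\]
The dataset is \emph{$\eps$-sufficient} if $\val(\cD)\ge(1-\eps)\opt$.
\end{definition}

Since $c^\cD$ is the posterior mean, $\val(\cD)$ is the best expected value achievable after observing $\cD$. Variables may be selected without being queried.

\begin{proposition}[Monotonicity and Subadditivity]\label{prop:basic}
For disjoint $\cD_1,\cD_2$, we have $\val(\cD_1)\le\val(\cD_1\cup\cD_2)\le\val(\cD_1)+\val(\cD_2)$.
\end{proposition}

\begin{definition}[Adaptive Policy]
An adaptive policy $\cA$ queries variables one at a time, using earlier answers and private randomness, and then outputs a feasible set $M^\circ$. Its value is $\val(\cA)=\E\,c(M^\circ)$. We write $q_e$ for the probability that it queries $e$, and $B=\sum_eq_e$ for its expected number of queries.
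\end{definition}

Until a policy queries $e$, its run does not depend on $c_e$. Hence
\begin{equation}\label{eq:indep}
\text{the events }\{e\text{ is queried}\}\text{ and }\{e\in M^\circ,\ e\text{ is not queried}\}\text{ are independent of }c_e.
\end{equation}

\begin{definition}[Pass/Fail Prior]
In a pass/fail prior, $e$ \emph{passes} with probability $p_e\in(0,1)$ and then $c_e=w_e>0$. Otherwise $c_e$ is negative enough that $\mu_e\le0$.
\end{definition}

Under such a prior, $\val(\cD)$ is the expected largest weight of a feasible set of passing variables in $\cD$. For a simple graph with $b\equiv1$, this is the \emph{stochastic matching problem}.

Some restriction on the columns of $A$ is unavoidable.

\begin{proposition}[Dense Columns]\label{prop:dense}
For every $k\ge2$ there are a packing program with at most $k$ constraints per variable, a pass/fail prior and a policy $\cA$ such that $\val(\cD)\ge0.9\,\val(\cA)$ implies $|\cD|\ge Be^{k/8}/5$.
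\end{proposition}

\section{Characterizing the Cost of Non-Adaptivity}

\subsection{The Geometry of Optimal Decisions}

A move between neighboring extreme points of $\cX$ can change many variables, but it changes the slack of at most two constraints. Our upper bounds rest on this fact.

\begin{proposition}[Stability]\label{prop:stable}
Let $s,s'\in\R^E$ have unique optimal feasible sets $M,M'$.
\begin{enumerate}
\item[(i)] If $s$ and $s'$ differ only at $e$, then $\sum_u|\deg_u(M)-\deg_u(M')|\le2$. Moreover, $M=M'$ unless $e\in M\cup M'$.
\item[(ii)] If $s'=s-\theta\mathbf 1$ with $\theta\ge0$, then $\deg_u(M')\le\deg_u(M)$ for all $u$.
\end{enumerate}
\end{proposition}

Call a random weight vector \emph{generic} if its coordinates are independent, integrable and atomless. A generic $s$ almost surely has a unique optimal set $M(s)$. Stability implies that the loads of different constraints are only weakly correlated.

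\begin{proposition}[Weak Dependence]\label{prop:cov}
If $s$ is generic and $d_u=\deg_u(M(s))$, then
\[
\sum_{u,v\in U}|\Cov(d_u,d_v)|\le4\,\E|M(s)|.
\]
\end{proposition}

Next we put prices on the constraints. For generic $a$ and $\ell\in\R_+^U$, write $\ell_e=\ell_u+\ell_v$ when $e$ joins $u$ and $v$. Let $s^\ell_e=a_e-\ell_e$, $M^\ell=M(s^\ell)$ and $\Phi(\ell)=\E\,s^\ell(M^\ell)$. Every feasible set pays at most $b^\top\ell$, so
\begin{equation}\label{eq:dual}
\E\max_Ma(M)\le\Phi(\ell)+b^\top\ell,\qquad \E\,a(M^\ell)=\Phi(\ell)+\sum_u\ell_u\,\E\deg_u(M^\ell).
\end{equation}

\begin{proposition}[Reserve Prices]\label{prop:prices}
The map $\ell\mapsto\E\deg_u(M^\ell)$ is continuous. The convex function $\Phi(\ell)+(1-\eps)b^\top\ell$ has a minimizer on $\R^U_+$. At any minimizer, $\E\deg_u(M^\ell)\le(1-\eps)b_u$ for all $u$, and
\[
\E\,a(M^\ell)=\Phi(\ell)+(1-\eps)b^\top\ell.
\]
\end{proposition}

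We call such a minimizer a vector of \emph{reserve prices} for $a$. Reserve prices lose at most an $\eps$ fraction of the value, and they leave every constraint slack with probability at least $\eps$. An optimal decision never omits a profitable variable whose two constraints are both slack. Together with weak dependence, this forces profitable variables to be few.

To state the bound, partition $E$ into \emph{classes} $P$ of variables with the same two endpoints $u,v$. Put $\beta_P=\min\{b_u,b_v\}$. A feasible set contains at most $\beta_P$ members of $P$.

\begin{proposition}[Few Profitable Variables]\label{prop:few}
Let $s$ be generic, let $M=M(s)$, and suppose $\E\deg_u(M)\le(1-\eps)b_u$ for all $u$. With $\Pi_P=\sum_{e\in P}\Pr[s_e>0]$,
\[
\sum_P\min\{\Pi_P,\beta_P\}\le\frac{3}{\eps^2}\,\E|M|.
\]
\end{proposition}

\begin{proof}
Fix a class $P$ with endpoints $u,v$, and let $H$ be the event that both constraints are slack in $M$. For $e\in P$ let $\pi_e=\Pr[s_e>0]$. We claim that
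\begin{equation}\label{eq:slack}
\pi_e\Pr[H]\le\Pr[e\in M].
\end{equation}
Let $H_e$ be the event that both constraints are slack in the best feasible set avoiding $e$. It is independent of $s_e$. If $H_e$ holds and $s_e>0$, adding $e$ improves that set, so $e\in M$. Thus $\pi_e\Pr[H_e]\le\Pr[e\in M]$. If $H$ holds and $e\notin M$, then $H_e$ holds and $s_e\le0$. Thus $\Pr[H]\le\Pr[e\in M]+(1-\pi_e)\Pr[H_e]$. Multiplying the last inequality by $\pi_e$ gives \eqref{eq:slack}.

Write $d_u=\deg_u(M)$. The relative slacks $1-d_u/b_u$ and $1-d_v/b_v$ lie in $[0,1]$ and have mean at least $\eps$. Their product vanishes outside $H$. Therefore
\[
\eps^2\le\Pr[H]+\frac{|\Cov(d_u,d_v)|}{b_ub_v}.
\]
Multiply by $\min\{\Pi_P,\beta_P\}$, and use \eqref{eq:slack} and $\beta_P\le b_ub_v$:
\[
\eps^2\min\{\Pi_P,\beta_P\}\le\E|M\cap P|+|\Cov(d_u,d_v)|.
\]
Now sum over $P$. Each class is a distinct unordered pair of vertices, so the covariances add up to at most $2\,\E|M|$ by Proposition~\ref{prop:cov}.
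\end{proof}

\subsection{Replacing an Adaptive Policy by a Fixed Dataset}

\begin{theorem}\label{thm:main}
Let $\cA$ be any adaptive policy. Let $\cD$ contain each $e\in E$ independently with probability $z_e=\min\{1,12q_e/\eps^3\}$. Then $\E\,\val(\cD)\ge(1-\eps)\val(\cA)$.
\end{theorem}

\begin{proof}
Put $K=12/\eps^3$ and $E_0=\{e:z_e<1\}$, so that $z_e=Kq_e$ on $E_0$.

\emph{Step 1: a coupling.} Run $\cA$ on $c$. Independently of this run and of each other, draw $\cD$, a copy $c'$ of $c$, and uniform variables $\xi_e\in[0,1]$. Define
\[
\hat c_e=\begin{cases}c_e& e\notin E_0,\\ c'_e& e\in E_0\cap\cD,\\ \mu_e& e\in E_0\setminus\cD,\end{cases}
\qquad a_e=\hat c_e+\gamma\xi_e,
\]
where $\gamma>0$. The vector $\hat c$ has the law of $c^\cD$, and $a$ is generic. Let $\ell$ be reserve prices for $a$, and write $s=s^\ell$ and $\Phi=\Phi(\ell)$. By Proposition~\ref{prop:prices},
\begin{equation}\label{eq:alg}
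\E\,\val(\cD)\ge\Phi+(1-\eps)b^\top\ell-\gamma|E|.
\end{equation}

Let $J$ consist of the members of $M^\circ\cap E_0$ that $\cA$ queried, and let $I=M^\circ\setminus J$. We have $\E\,c(I)\le\E\,a(I)$. Indeed, $c_e\le a_e$ for $e\notin E_0$. For $e\in E_0$, \eqref{eq:indep} gives $\E[c_e\mathbf 1_{e\in I}]=\mu_e\Pr[e\in I]$, while $a_e$ is independent of $I$ and has mean at least $\mu_e$. Hence
\begin{equation}\label{eq:policy}
\val(\cA)\le\E\,s(I)+\E\sum_{e\in J}(c_e-\ell_e)+b^\top\ell.
\end{equation}

\emph{Step 2: substitutes.} For a class $P$ and $\theta\ge0$, let
\[
W_P(\theta)=|\{e\in P\cap E_0\cap\cD: c'_e-\ell_e>\theta\}|,\qquad \tau_P=\min\{\theta\ge0:W_P(\theta)<\beta_P\}.
\]
The threshold $\tau_P$ is independent of $c$ and of the run of $\cA$. If $\tau_P>0$, at least $\beta_P$ members of $P$ have $s_e\ge\tau_P$. Since $|M^\circ\cap P|\le\beta_P$, at least $|J\cap P|$ of them lie outside $I$, and we substitute them for $J\cap P$. If $\tau_P=0$, we discard $J\cap P$. The resulting set is feasible, so
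\[
\Phi\ge\E\,s(I)+\E\sum_P|J\cap P|\,\tau_P.
\]
With \eqref{eq:policy}, this gives
\begin{equation}\label{eq:resid}
\val(\cA)\le\Phi+b^\top\ell+\Xi,\qquad \Xi=\E\sum_P\sum_{e\in J\cap P}(c_e-\ell_e-\tau_P)_+.
\end{equation}

\emph{Step 3: the residual.} Write $(c_e-\ell_e-\tau_P)_+=\int_0^\infty\mathbf 1\{\tau_P\le\theta<c_e-\ell_e\}\,d\theta$. By \eqref{eq:indep}, for $e\in E_0$,
\[
\Pr[e\in J,\ c_e-\ell_e>\theta]\le q_e\Pr[c_e-\ell_e>\theta]=\frac{z_e}{K}\Pr[c'_e-\ell_e>\theta].
\]
Setting $\Lambda_P(\theta)=\E W_P(\theta)$, we obtain
\[
\Xi\le\frac1K\int_0^\infty\sum_P\Lambda_P(\theta)\Pr[W_P(\theta)<\beta_P]\,d\theta.
\]
Each summand is at most $4\min\{\Lambda_P(\theta),\beta_P\}$. This is immediate if $\Lambda_P(\theta)\le2\beta_P$. Otherwise, $W_P(\theta)$ is a sum of independent indicators, and Chebyshev's inequality bounds the probability by $4/\Lambda_P(\theta)$.

Let $M_\theta=M(s-\theta\mathbf 1)$. By Propositions~\ref{prop:stable}(ii) and~\ref{prop:prices}, $\E\deg_u(M_\theta)\le(1-\eps)b_u$. Also $\Lambda_P(\theta)\le\sum_{e\in P}\Pr[s_e-\theta>0]$. Applying Proposition~\ref{prop:few} to $s-\theta\mathbf 1$ therefore yields
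\[
\Xi\le\frac{12}{K\eps^2}\int_0^\infty\E|M_\theta|\,d\theta=\eps\,\Phi.
\]
The equality holds because $\theta\mapsto\max_M(s(M)-\theta|M|)$ is piecewise linear, has slope $-|M_\theta|$, and vanishes for large $\theta$.

By \eqref{eq:resid}, $(1-\eps)\val(\cA)\le(1-\eps^2)\Phi+(1-\eps)b^\top\ell$. Since $\Phi\ge0$, \eqref{eq:alg} gives $\E\,\val(\cD)\ge(1-\eps)\val(\cA)-\gamma|E|$. Let $\gamma\to0$.
\end{proof}

The dataset is built from the numbers $q_e$ alone, and the prices serve only in the analysis. Because the guarantee is per variable, it also compares costs: for any nonnegative query costs, the expected cost of $\cD$ is at most $12/\eps^3$ times that of $\cA$. When queries are counted, randomness can be removed.

\begin{corollary}\label{cor:det}
If $B\ge1$, some deterministic dataset with $|\cD|\le\lceil24B/\eps^3\rceil$ has $\val(\cD)\ge(1-2\eps)\val(\cA)$.
\end{corollary}

\subsection{The Exponent Three Is Optimal}

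\begin{theorem}\label{thm:adlower}
For every sufficiently small $\eps$ there are a bipartite instance with $b\equiv1$, a pass/fail prior and a policy $\cA$ with $B\ge1$ that have the following property. Every dataset, deterministic or random, with $\E\,\val(\cD)\ge(1-\eps)\val(\cA)$ satisfies
\[
\E|\cD|\ge B\,\eps^{-3}\,2^{-O(\sqrt{\log(1/\eps)})}.
\]
\end{theorem}

In the construction, a variable is worth querying only when three events coincide, each of probability about $\eps$. Two of them say that its endpoints are available. The third says that a hidden state of the instance equals the variable's label. An adaptive policy learns the state first, whereas a fixed dataset has to cover all states.

The difficulty is to create such a state from independent coins, since by Proposition~\ref{prop:stable} one coin affects at most two constraints. We use the fluctuations of large pools: about $1/\eps^2$ coins produce a surplus or a shortage of about $1/\eps$, which is enough to open or close $1/\eps$ groups of constraints together. These signals then select one induced matching of a dense Ruzsa--Szemer\'edi graph.

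\section{A Data Collection Algorithm: Finding Near-Minimal Datasets}

We turn to the second question, for stochastic matching. The graph is simple, $b\equiv1$, and the prior is pass/fail with $p_e\ge p$. Let $r$ be the expected size of a largest matching of passing edges. Thus $r\le|U|/2$, and $r=\opt$ for unit weights.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Algorithm 1: Data Selection by Pricing}
\begin{enumerate}
\item Fix $\gamma\in(0,1)$ with $\gamma|E|\le\eps\,\opt$. Consider the generic weights $a_e=w_e+\gamma\xi_e$ if $e$ passes and $a_e=-1-\xi_e$ otherwise, where the $\xi_e$ are independent and uniform on $[0,1]$.
\item Find reserve prices $\ell$ for $a$. They depend only on the law of $a$.
\item Draw $\xi$ and return $\cD=\{e:w_e+\gamma\xi_e>\ell_e\}$.
\end{enumerate}}}

\begin{remark}[Exact Sufficiency of the Priced Task]\label{rem:exact}
Fix $\xi$, and let the priced values range over the open box $\prod_e(-\infty,w_e+\gamma\xi_e-\ell_e)$. No variable outside $\cD$ is ever selected. The empty set, and each singleton in $\cD$, is the unique optimum somewhere in the box. The differences of reachable optimal solutions therefore span exactly the coordinates in $\cD$. So Algorithm~1 returns the dataset that the criterion of \cite{BBAO25} prescribes for the priced task.
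\end{remark}

\begin{theorem}[Correctness]\label{thm:upper}
Let $L=\dfrac{2\ln(1/\eps)}{\eps p}+\dfrac2{\eps^2}$.
\begin{enumerate}
\item[(i)] For arbitrary weights, Algorithm~1 satisfies $\E|\cD|\le Lr$ and $\E\,\val(\cD)\ge(1-2\eps)\opt$. In particular, some $4\eps$-sufficient dataset has at most $2Lr$ queries.
\item[(ii)] For unit weights, some $7\eps$-sufficient dataset has at most $2L$ queries at every vertex.
\end{enumerate}
\end{theorem}

\begin{theorem}[Optimality]\label{thm:lower}
Let $p\le1/2$, let $\eps$ be smaller than an absolute constant, and put
\[
L_1=\frac1{64\,\eps p},\qquad L_2=\eps^{-2}\,2^{-O(\sqrt{\log(1/\eps)})}.
\]
For each $i\in\{1,2\}$ there is a simple bipartite graph with unit weights in which every $\eps$-sufficient dataset has at least $L_ir$ queries in total, and at least $L_i$ queries at some vertex. All $p_e$ equal $p$ for $i=1$, and all equal $1/2$ for $i=2$.
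\end{theorem}

The worst-case number of queries per matched pair is therefore $1/(\eps p)+1/\eps^2$, up to a factor $\eps^{-o(1)}$ that does not depend on $p$. There are two regimes. For $p\le\eps$, the data is spent finding a passing edge between available vertices. For $p\ge\eps$, it is spent overcoming the correlations that the optimization itself creates.

\section{Application: Hiring Interviews}

The experience-constrained problem of \cite{BBAO25} caps the total number of hires and the number in each experience group. Each candidate then appears in at most two constraints. The same is true under any two families of disjoint quotas, such as one by department and one by funding source. Suppose a candidate's value is a known function of the resume plus an independent residual with an arbitrary integrable law.

\paragraph{Building the interview list.} Take any sequential interviewing procedure, including an optimal one, and let $q_e$ be the probability that it interviews candidate $e$. Invite $e$ with probability $\min\{1,12q_e/\eps^3\}$, hold all interviews at once, and make the best hires given the results. By Theorem~\ref{thm:main}, the expected loss is at most an $\eps$ fraction of the sequential procedure's value, whatever the pool size and the quotas. Candidates may be hired without an interview. If each candidate can be interviewed once and the results carry independent noise, the same statement holds with $c_e$ replaced by the posterior mean after the interview.

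\paragraph{Limits.} The instance in Theorem~\ref{thm:adlower} is a hiring problem with two families of quotas. For that class, no rule for drawing up the list improves the exponent. We make no such claim for a single family of groups under a total cap.

\section{Conclusion and Limitations}

For packing programs with two constraints per variable, choosing data in advance costs a factor $\eps^{-3+o(1)}$ in the worst case. For stochastic matching, the size of an $\eps$-sufficient dataset is now known up to a factor $\eps^{-o(1)}$.

Several questions remain. The upper bounds use independence, so they do not cover an unknown factor shared by all values. For weighted graphs, our matching upper bound concerns the total number of queries, and we prove the sharp bound per vertex only for unit weights. With $k>2$ constraints per variable, the overhead is at least exponential in $k$, and we have not determined its dependence on $\eps$. Finally, our results measure data and give no running-time guarantees.

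\appendix

\section{Proofs}

\subsection{Proof of Proposition \ref{prop:basic}}
The first inequality is Jensen's, since $c^{\cD_1}$ is the conditional expectation of $c^{\cD_1\cup\cD_2}$ given the values in $\cD_1$. For the second, every feasible $M$ splits into two feasible sets, with $c^{\cD_1\cup\cD_2}(M)=c^{\cD_1}(M\setminus\cD_2)+c^{\cD_2}(M\cap\cD_2)$. \qed

\subsection{Proof of Proposition \ref{prop:dense}}
Take $n$ constraints of capacity one. Each has a \emph{singleton} variable of weight $1$ that passes with probability $1/2$. Each $k$-set $S$ of constraints has a bundle of variables of weight $k/4$ that use $S$ and pass with probability $p_0=1/(2k)$.

The policy queries all singletons and selects those that pass. It divides the remaining constraints into $k$-sets, leaving fewer than $k$ over, and queries each corresponding bundle until a variable passes. Its value tends to $(1/2+1/8)n$ to first order as $n$ and the bundles grow, so we may assume $\val(\cA)\ge0.62n$. Also $B\le n+n/(2kp_0)=n/(kp_0)$.

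Let $Y_S$ count the passing singletons in $S$. Selecting a variable on $S$ excludes them, so it gains at most $(k/4-Y_S)_+$ over selecting all passing singletons. By Hoeffding's inequality, $\Pr[Y_S<k/4]\le e^{-k/8}$. Hence $\val(\cD)\le n/2+p_0|\cD|(k/4)e^{-k/8}$. To reach $0.558n$, we need $|\cD|\ge0.232\,e^{k/8}n/(kp_0)$. \qed

\subsection{Proof of Proposition \ref{prop:stable}}
At each vertex, pair the incident edges of $M\setminus M'$ with those of $M'\setminus M$ until one kind runs out. Following the pairings partitions $M\triangle M'$ into alternating trails. Each trail is closed or has two unpaired ends. The unpaired ends at $u$ are all of one kind, and there are $|\deg_u(M)-\deg_u(M')|$ of them. For each trail $Q$, the degrees of $M\triangle Q$ and $M'\triangle Q$ therefore lie between those of $M$ and $M'$, and both sets are feasible. Uniqueness of the optima gives
\[
s(Q\cap M)>s(Q\cap M'),\qquad s'(Q\cap M)<s'(Q\cap M').
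\]
In case (i), these inequalities force $e\in Q$. So there is at most one trail, and there is none unless $e\in M\triangle M'$. In case (ii), they force $|Q\cap M|>|Q\cap M'|$. Then $Q$ has two unpaired ends, both in $M$. So no vertex has a larger degree in $M'$. \qed

\subsection{Proof of Proposition \ref{prop:cov}}
We use a standard resampling identity (see \cite{Chatterjee}). Number the variables and let $s'$ be an independent copy of $s$. Let $s^{(i)}$ be $s$ with coordinate $i$ taken from $s'$, and let $s^{[i]}$ be $s$ with coordinates $1,\dots,i$ taken from $s'$. For bounded $f,g$, telescoping $g(s)-g(s')$ gives
\begin{align*}
\Cov(f(s),g(s))&=\sum_i\E\big[f(s)\big(g(s^{[i-1]})-g(s^{[i]})\big)\big]\\
&=\frac12\sum_i\E\big[\big(f(s)-f(s^{(i)})\big)\big(g(s^{[i-1]})-g(s^{[i]})\big)\big].
\end{align*}
The second equality follows by exchanging $s_i$ and $s'_i$. Apply this to $f=d_u$ and $g=d_v$, and sum over $u,v$. With $d(\cdot)$ denoting the degree vector of the optimum,
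\[
\sum_{u,v}|\Cov(d_u,d_v)|\le\frac12\sum_i\E\big[\|d(s)-d(s^{(i)})\|_1\,\|d(s^{[i-1]})-d(s^{[i]})\|_1\big].
\]
By Proposition~\ref{prop:stable}(i), both norms are at most $2$, and the first vanishes unless $i\in M(s)\cup M(s^{(i)})$. That event has probability at most $2\Pr[i\in M(s)]$. Summing gives $4\,\E|M(s)|$. \qed

\subsection{Proof of Proposition \ref{prop:prices}}
For each fixed $\ell$, the optimum is almost surely unique, and hence constant in a neighborhood of $\ell$. Dominated convergence shows that $\E\deg_u(M^\ell)$ is continuous and equals $-\partial\Phi/\partial\ell_u$. The function $\Phi$ is convex and nonnegative, so $\Phi(\ell)+(1-\eps)b^\top\ell$ is coercive on $\R_+^U$. At a minimizer, $\E\deg_u(M^\ell)\le(1-\eps)b_u$, with equality when $\ell_u>0$. Substitute this into \eqref{eq:dual}. \qed

\subsection{Proof of Corollary \ref{cor:det}}
Let $t=\lceil24B/\eps^3\rceil$, and let $V$ be the largest value of a dataset of size at most $t$. For the random dataset of Theorem~\ref{thm:main}, the size $N=|\cD|$ has mean and variance at most $t/2$. Splitting $\cD$ into parts of size at most $t$, Proposition~\ref{prop:basic} gives
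\[
\val(\cD)\le V\big(1+(N/t)\mathbf 1_{N>t}\big).
\]
When $N>t$, we have $(N-\E N)^2\ge N^2/4\ge Nt/4$. So $\E[(N/t)\mathbf 1_{N>t}]\le4\,\mathrm{Var}(N)/t^2\le2/t\le\eps$. Thus $(1+\eps)V\ge(1-\eps)\val(\cA)$. Since $V\ge0$, the claim follows. \qed

\section{Proof of Theorem \ref{thm:upper}: Correctness}

Take $a$ as in Algorithm~1. For any prices $\ell\ge0$, let $M=M^\ell$ and $\cD=\{e:w_e+\gamma\xi_e>\ell_e\}$. The matching $M$ uses only passing edges of $\cD$, and $\xi$ is independent of which edges pass. Hence
\begin{equation}\label{eq:val}
\E\,\val(\cD)\ge\E\,a(M)-\eps\,\opt,\qquad \E|M|\le r,\qquad \Phi(\ell)+\sum_u\ell_u\ge\opt,
\end{equation}
where the last inequality comes from \eqref{eq:dual}. Let $F_u$ indicate that $u$ is unmatched in $M$, and put
\[
f_u=\E F_u,\qquad z_e=\Pr[e\in\cD],\qquad \Delta_u=\sum_{e\ni u}z_e,\qquad \Gamma_u=\sum_{v\ne u}|\Cov(F_u,F_v)|.
\]
Proposition~\ref{prop:cov} gives $\sum_u\Gamma_u\le4r$.

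\begin{lemma}\label{lem:vertex}
If $f_v\ge\eps$ for all $v$, then $\eps f_u\Delta_u\le p^{-1}f_u\ln(1/f_u)+\Gamma_u$ for every $u$, and $\E|\cD|\le Lr$.
\end{lemma}

\begin{proof}
Let $M'$ be the priced optimum of the graph without $u$. Let $Z$ be the sum of $p_{uv}z_{uv}$ over the neighbors $v$ of $u$ that $M'$ leaves unmatched. If $F_u=1$, then $M=M'$, and none of these edges $uv$ has positive priced weight. Given the weights away from $u$, the edges have positive priced weight independently, with probabilities $p_{uv}z_{uv}$. So the conditional probability that $F_u=1$ is at most $e^{-Z}$, and $\E[F_ue^Z]\le1$. Jensen's inequality gives $\E[Z\mid F_u=1]\le\ln(1/f_u)$. Since $p_{uv}\ge p$,
\[
p\sum_vz_{uv}\,\E[F_uF_v]\le f_u\ln(1/f_u).
\]
The first claim follows from $\E[F_uF_v]\ge\eps f_u-|\Cov(F_u,F_v)|$ and $z_{uv}\le1$.

Dividing by $\eps f_u$ gives $\Delta_u\le\ln(1/f_u)/(\eps p)+\Gamma_u/\eps^2$. By convexity, $\ln(1/f)\le2(1-f)\ln(1/\eps)$ for $f\in[\eps,1]$. Also $\sum_u(1-f_u)=2\,\E|M|\le2r$. Summing gives $2\,\E|\cD|=\sum_u\Delta_u\le2Lr$.
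\end{proof}

\paragraph{Part (i).} Reserve prices satisfy $f_u\ge\eps$, so $\E|\cD|\le Lr$. By Proposition~\ref{prop:prices} and \eqref{eq:val}, $\E\,a(M)\ge(1-\eps)\opt$ and $\E\,\val(\cD)\ge(1-2\eps)\opt$. Apply Markov's inequality to the nonnegative variables $|\cD|$ and $\opt-\val(\cD)$. Each exceeds twice its mean with probability less than $1/2$, so some outcome satisfies both bounds.

\paragraph{Part (ii).} Here $r=\opt$. We choose prices that also control the expected degrees. The functions
\[
g_u(\ell)=\max\{\eps-f_u(\ell),\ \Delta_u(\ell)-L\}
\]
are continuous. By Brouwer's theorem, the map sending $\ell$ to the projection of $\ell+g(\ell)$ onto $[0,2]^U$ has a fixed point. At this point $\ell_u<2$, because $\ell_u=2$ would give $f_u=1$, $\Delta_u=0$ and $g_u<0$. Consequently $f_u\ge\eps$ and $\Delta_u\le L$ for all $u$, and one of the two is an equality whenever $\ell_u>0$.

Let $S=\{u:\Delta_u=L\}$. For $u\in S$, Lemma~\ref{lem:vertex} gives $f_u\le\eps\Gamma_u/2$. Hence $\sum_{u\in S}f_u\le2\eps r$. By \eqref{eq:dual} and \eqref{eq:val},
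\[
\E\,a(M)=\Phi(\ell)+\sum_u\ell_u(1-f_u)\ge\Phi(\ell)+(1-\eps)\sum_u\ell_u-2\sum_{u\in S}f_u\ge(1-5\eps)\opt.
\]
So $\E\,\val(\cD)\ge(1-6\eps)\opt$.

Finally, delete all queries at vertices whose degree in $\cD$ exceeds $2L$. Each such vertex costs at most one matched edge. Edges enter $\cD$ independently, so by Chebyshev's inequality the expected number of these vertices is at most $\sum_u\Delta_u/L^2\le2r/L\le\eps\,\opt$. Some outcome of the remaining dataset is therefore $7\eps$-sufficient. \qed

\section{Proofs of Theorems \ref{thm:adlower} and \ref{thm:lower}}

All instances in this section have unit weights and $b\equiv1$. Each consists of \emph{core} vertices, some of which have private leaves attached. A core vertex is \emph{bare} if none of its leaf edges passes. In particular, a core vertex without leaves is bare. Every edge meets the core, so $\opt=r$ is at most the number of core vertices.

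\subsection{The Bound $L_1$}
Let the core be $K_{n,n}$, and let every edge pass with probability $p$. Give each core vertex the same number of leaves, chosen so that it is bare with probability $\rho\in[8\eps,16\eps]$. This is possible because $1-p\ge1/2$. Let $Y$ count the core vertices that are not bare.

Match these vertices to leaves. As $n\to\infty$, each side has $(1+o(1))\rho n$ bare vertices with probability tending to one. By Lemma~\ref{lem:pm}, $\opt\ge\E Y+(1-o(1))\rho n$.

If $\cD$ contains $N$ core edges, then $\val(\cD)\le\E Y+p\rho^2N$, because at most $Y$ edges of a matching meet a core vertex that is not bare. Since $\opt\le2n$, an $\eps$-sufficient dataset has
\[
p\rho^2N\ge(1-o(1))\rho n-2\eps n\ge\rho n/2
\]
for large $n$. Hence $N\ge n/(32\eps p)$. Both claims follow, as $r\le2n$ and the core has $2n$ vertices. \qed

\subsection{An Instance with a Hidden State}

Fix a large integer $k$ and put
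\[
H=2^k,\qquad T=H^k=2^{k^2},\qquad m=kH^2,\qquad h=4m^2,\qquad G=\{0,\dots,H-1\}^k.
\]
For $x,\nu\in G$, both $\|\nu\|^2$ and $\ip x\nu$ lie in $\{0,\dots,m-1\}$. By pigeonhole, there are integers $R,t$ for which
\[
\cS=\{(x,\nu)\in G^2:\|\nu\|^2=R,\ \ip x\nu=t\}\quad\text{satisfies}\quad|\cS|\ge T^2/m^2.
\]
Using a sphere to produce induced matchings is the classical device of \cite{Behrend,RSz}. For related constructions with inner products, see \cite{Fischer}. Our task is to make independent edges select one of these matchings.

\paragraph{Groups and signals.} There is a \emph{left group} for each $x\in G$, with threshold $t_x=t$. There is a separate \emph{right group} for each $y\in\{0,\dots,2H-1\}^k$ whose threshold
\[
t_y=(H-1)\sum_iy_i-t-R
\]
is nonnegative. If $(x,\nu)\in\cS$, then $y=x+\nu$ is a right group, because $t+R=\ip y\nu\le(H-1)\sum_iy_i$. There are at most $2^{k+1}T$ groups, and all thresholds are at most $2m$. A \emph{signal} is a pair $(i,l)\in\{1,\dots,k\}\times\{0,\dots,k-1\}$.

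\paragraph{The graph.} To \emph{join} two sets of vertices is to include all edges between them. The core has three kinds of vertices.
\begin{itemize}
\item \emph{Tokens.} Each group $g$ has $h(t_g+\frac12)T$ tokens, each with $k^2$ leaves.
\item \emph{Absorbers.} For each group $g$ and signal $(i,l)$ there are $h\,g_i2^l$ absorbers. They have no leaves and are joined to the tokens of $g$. They are called left or right according to their group. Their total number $n_A$ is at most $2^{k+2}hmT$. Every signal has at least $h$ absorbers on each side, since the group with all coordinates maximal exists on each side.
\item \emph{Pools.} Each signal has a left pool and a right pool of $n_P=16k^4n_A^2$ vertices each, with one leaf per vertex. The two pools are joined to each other. The left pool is joined to the left absorbers of the signal, and the right pool to its right absorbers.
\end{itemize}
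Finally, for each $(x,\nu)\in\cS$, join the tokens of the left group $x$ to those of the right group $x+\nu$. These are the \emph{main edges}, with \emph{label} $\nu$.

Every edge passes with probability $1/2$, so a token is bare with probability $1/T$. The graph is simple. It is bipartite, with left tokens, left pools and right absorbers on one side of the core. For an absolute constant $\kappa$, the core has at most $2^{\kappa k}T^2$ vertices, and the expected number of bare tokens is at most $2^{\kappa k}T$.

We also need a \emph{bundled version}. There, each main edge is replaced by parallel edges that pass with some probability $p_0$, enough of them that at least one passes with probability at least $1/2$.

\begin{lemma}\label{lem:regret}
For large $k$, in either version, every dataset satisfies
\[
\opt-\val(\cD)\ge\frac T4-\frac1{T^3}\sum_{e\in\cD,\ e\text{ main}}p_e.
\]
\end{lemma}

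\begin{proof}
\emph{The state.} Call a signal \emph{decisive} if the numbers of bare vertices in its two pools differ by at least $n_A$. Their difference plus $n_P$ has law $\mathrm{Bin}(2n_P,1/2)$, whose point probabilities are at most $n_P^{-1/2}$. So a signal fails to be decisive with probability at most $2n_A/\sqrt{n_P}=1/(2k^2)$.

Suppose all signals are decisive. For each signal, call the pool with more bare vertices \emph{larger}. Its absorbers are \emph{inactive}, and the signal's absorbers on the other side are \emph{active}. Set $\omega_{il}=1$ if the right pool of $(i,l)$ is larger, and $\omega_{il}=0$ otherwise. The \emph{state} is the vector $\omega\in G$ with $\omega_i=\sum_l2^l\omega_{il}$. By symmetry and independence, every $\omega\in G$ occurs with the same probability, which lies between $1/(2T)$ and $1/T$.

A group $g$ has $h\lambda_g$ active absorbers, where
\[
\lambda_x=\ip x\omega\ \text{ for left groups},\qquad \lambda_y=(H-1)\sum_iy_i-\ip y\omega\ \text{ for right groups}.
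\]
Call $g$ \emph{open} if $\lambda_g\le t_g$, and \emph{closed} otherwise. So a left group $x$ is open exactly when $\ip x\omega\le t$, and a right group $y$ exactly when $\ip y\omega\ge t+R$.

Suppose $\|\omega\|^2=R$. If a main edge with label $\nu$ joins two open groups, subtracting these inequalities gives $\ip\nu\omega\ge R$. Then $\|\nu-\omega\|^2\le0$, so
\begin{equation}\label{eq:label}
\text{every main edge between open groups has label }\omega.
\end{equation}
Conversely, if $(x,\omega)\in\cS$, then $x$ and $x+\omega$ are both open.

\emph{The tokens.} The number of bare tokens of $g$ is binomial, with mean $h(t_g+\frac12)\in[h/2,3hm]$. By Chernoff's bound, it deviates from its mean by more than $h/4$ with probability at most $2e^{-h/(144m)}=2e^{-m/36}$. Since $m=k4^k$ and there are at most $2^{k^2+k+1}$ groups, with probability $1-o(1)$ no group has such a deviation. This event is independent of the state. When it holds, every group has at least $h/4$ bare tokens. An open group then has at least $h/4$ more bare tokens than active absorbers, and a closed group has fewer bare tokens than active absorbers.

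\emph{A large matching.} Assume that all signals are decisive, that $\|\omega\|^2=R$, and that no group deviates. Plan the following matching.
\begin{enumerate}
\item Match every core vertex that is not bare to one of its leaves.
\item For each signal, match the bare vertices of the smaller pool, together with the inactive absorbers, to bare vertices of the larger pool.
\item In each open group, match the active absorbers to bare tokens. In each closed group, match the bare tokens to active absorbers.
\item For each $x$ with $(x,\omega)\in\cS$, match $h/4=m^2$ unused bare tokens of $x$ to unused bare tokens of $x+\omega$.
\end{enumerate}
The counts above show that there are enough partners in each step. Fix the partner sets as a function of the leaf edges only. Steps 2--4 then ask for perfect matchings in at most $2^{O(k^2)}$ vertex-disjoint complete bipartite graphs. Each nonempty one has at least $m^2$ vertices per side, and its edges are independent of the leaf edges. By Lemma~\ref{lem:pm}, all of them have perfect matchings of passing edges with conditional probability $1-o(1)$.

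Let $\mathcal G$ be the event that the three assumptions hold and the plan succeeds. For large $k$, each $\omega$ with $\|\omega\|^2=R$ satisfies $\Pr[\mathcal G,\ \text{state}=\omega]\ge1/(4T)$. On $\mathcal G$ there is a matching of size $C+m^2n(\omega)$, where $C$ counts the edges from steps 1--3 and $n(\omega)=|\{x:(x,\omega)\in\cS\}|$.

\emph{A cover.} On $\mathcal G$, consider the following vertices:
\begin{itemize}
\item the core vertices that are not bare;
\item the bare vertices of the smaller pools, and the inactive absorbers;
\item the active absorbers of open groups, and the bare tokens of closed groups.
\end{itemize}
There are exactly $C$ of them. They cover every passing leaf edge, and every edge with a core endpoint that is not bare. Among the other edges, an edge between pools meets the smaller pool. An edge from a pool to an absorber meets the smaller pool or an inactive absorber. An edge from an absorber to a token meets an inactive absorber, an active absorber of an open group, or a token of a closed group. The only uncovered passing edges are therefore main edges between bare tokens of open groups. By \eqref{eq:label}, these have label $\omega$.

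Let $X$ count the passing main edges of $\cD$ that have two bare endpoints and whose label is the state, with $X=0$ if some signal is not decisive. On $\mathcal G$, every matching of passing edges in $\cD$ has size at most $C+X$. Outside $\mathcal G$, it is no larger than the full-information optimum. Hence
\[
\opt-\val(\cD)\ge\E[\mathbf 1_{\mathcal G}\,m^2n(\omega)]-\E X\ge\frac{m^2|\cS|}{4T}-\E X\ge\frac T4-\E X.
\]
By independence, a main edge $e\in\cD$ is counted by $X$ with probability at most $p_e\cdot T^{-2}\cdot T^{-1}$. This proves the lemma.
\end{proof}

Given a small $\eps$, choose the largest $k$ with $16\,\eps\,2^{\kappa k}T\le1$. Increasing $k$ by one multiplies $T$ by $2^{2k+1}$, so
\begin{equation}\label{eq:params}
k\le\sqrt{\log_2(1/\eps)},\qquad T\ge\eps^{-1}2^{-O(k)}.
\end{equation}
Also $2\eps\,\opt\le2\eps\,2^{\kappa k}T^2\le T/8$. By Lemma~\ref{lem:regret}, every deterministic or random dataset with $\E\,\val(\cD)\ge(1-2\eps)\opt$ satisfies
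\begin{equation}\label{eq:need}
\E\sum_{e\in\cD,\ e\text{ main}}p_e\ge T^4/8.
\end{equation}

\subsection{The Bound $L_2$}
In the version without bundles, \eqref{eq:need} shows that an $\eps$-sufficient dataset contains at least $T^4/4$ main edges. These edges lie in a core of at most $2^{\kappa k}T^2$ vertices, and $r\le2^{\kappa k}T^2$. Both $|\cD|/r$ and the maximum degree of $\cD$ are therefore at least $2^{-\kappa k}T^2/4$. By \eqref{eq:params}, this is $\eps^{-2}2^{-O(\sqrt{\log(1/\eps)})}$. This completes the proof of Theorem~\ref{thm:lower}. \qed

\subsection{Proof of Theorem \ref{thm:adlower}}
Let $N_0$ be the number of edges that are not main. Use the bundled version with $p_0=1/N_0$, and make the bundles large enough that each contains a passing edge with probability at least $1-\eps$.

The policy first queries all $N_0$ edges that are not main. It then finds a maximum matching $M_0$ in the graph formed by the passing ones and all bundles, as though every bundle contained a passing edge. Replacing an edge by a passing leaf edge at the same core vertex never reduces the size of a matching. So we may take $M_0$ to match every core vertex that is not bare to a leaf. Its bundles then join bare tokens, and their expected number is at most $2^{\kappa k}T$. The policy queries each of these bundles until an edge passes or the bundle is exhausted, and outputs the realized part of $M_0$.

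The matching $M_0$ is at least as large as the full-information optimum, and it is chosen independently of the bundles. Each bundle searched takes at most $1/p_0=N_0$ queries in expectation. Hence
\[
\val(\cA)\ge(1-\eps)\opt,\qquad 1\le B\le N_0(1+2^{\kappa k}T).
\]
A dataset with $\E\,\val(\cD)\ge(1-\eps)\val(\cA)$ has expected value at least $(1-2\eps)\opt$. By \eqref{eq:need},
\[
\E|\cD|\ge N_0T^4/8\ge B\,2^{-\kappa k}T^3/16.
\]
The theorem follows from \eqref{eq:params}. \qed

\section{A Useful Lemma}

\begin{lemma}\label{lem:pm}
Suppose each edge of $K_{n,n}$ is present independently with probability at least $p$. The probability that there is no perfect matching is at most $2\sum_{j\ge1}\big(n^2(1-p)^{n/2}\big)^j$. For fixed $p$ this tends to zero as $n\to\infty$. For $p=1/2$ and large $n$, it is at most $2^{-n/4}$.
\end{lemma}

\begin{proof}
If there is no perfect matching, Hall's theorem gives sets of sizes $j$ and $n+1-j$ on opposite sides with no edge between them, for some $1\le j\le(n+1)/2$. There are at most $2\binom nj\binom n{j-1}\le2n^{2j}$ choices of these sets, and each choice requires at least $jn/2$ edges to be absent.
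\end{proof}

\end{document}
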